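\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bK}{\mathbf{K}}
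\newcommand{\sm}{\mathsf{m}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Integral points with fixed invariants via orbital integrals]{An asymptotic formula for the number of integral points with fixed invariants in a reductive Lie algebra via orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a fibre of the adjoint quotient of a reductive Lie algebra $\fg$ over a number field, and let $N(X,T)$ be the number of points of norm at most $T$ in the intersection of $X$ with a lattice. We prove that $N(X,T)\sim cT^{\delta}(\log T)^r$ with $c>0$ whenever this intersection is non-empty. We determine $\delta$ and $r$, and we express $c$ through orbital integrals. There is no hypothesis on the field, the Lie algebra, the fibre, the lattice or the norm. For quasi-split $\fg$ we write the coefficient of the largest possible term as the volume of a polytope times a finite sum of products of local $\kappa$-orbital integrals.

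For $\fg=\mathfrak{gl}_n$ the fibre consists of the matrices with a fixed characteristic polynomial. Thus the formulas of Eskin--Mozes--Shah and Jeon--Lee, and their recent extensions by Cai--Deng and Luo--Song--Zeng, extend to all reductive Lie algebras.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a number field of degree $d$ and let $\fg$ be a reductive Lie algebra over $k$. Let $G$ be the simply connected group with Lie algebra $[\fg,\fg]$. Prescribing values in $k$ for the $G$-invariant polynomials defines a variety $X\subset\fg$, a fibre of $\fg\to\fg/\!\!/G$. Let $\Lambda\subset\fg(k)$ be an $\cO_k$-lattice or a translate of one, and let $\|\cdot\|$ be any norm on the real vector space $\fg(k_\infty)$. We study
\[
N(X,T)=\#\{x\in X(k)\cap\Lambda\mid \|x\|\le T\}\qquad (T\to\infty).
\]

The basic example is $\Lambda=\mathfrak{gl}_n(\cO_k)$ with the Hilbert--Schmidt norm, where one counts matrices with a given characteristic polynomial $\chi$. Eskin, Mozes and Shah \cite{EMS96} treated irreducible $\chi$ over $\Q$. For irreducible $\chi$ over $k$, with $K=k[t]/(\chi)$, Jeon and Lee \cite{JL} proved
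\begin{equation}\label{eq:JL}
N(X,T)\sim C_T\Big(\prod_{v<\infty}\frac{\cO_{\chi,v}}{q_v^{S_v(\chi)}}+\epsilon\,(n-1)\Big).
\end{equation}
Here $C_T$ is an explicit multiple of $T^{dn(n-1)/2}$, $\cO_{\chi,v}$ is the orbital integral of the characteristic function of $\mathfrak{gl}_n(\cO_v)$, and $q_v^{S_v(\chi)}$ is the index of $\cO_v[t]/(\chi)$ in its normalization. One has $\epsilon=1$ if $K/k$ is unramified Galois, and $\epsilon=0$ otherwise. Their hypotheses are
\begin{equation}\label{eq:JLcond}
\left\{\begin{array}{l}
\textit{(1) $K$ is totally real};\\
\textit{(2) $k=\Q$ or $n$ is prime};\\
\textit{(3) when $\epsilon=1$, either $\chi(0)=1$ or $\chi$ splits above all primes $p\le n$}.
\end{array}\right.
\end{equation}
These hypotheses, and then irreducibility, have since been removed \cite{CD,LSZ}. In this paper we remove the restriction to $\mathfrak{gl}_n(\cO_k)$. We obtain the asymptotics for every $\fg$, every fibre and every $\Lambda$. This covers symplectic, orthogonal and hermitian matrices, arbitrary orders in central simple algebras, and the exceptional Lie algebras.

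\subsection{Backgrounds}
Formula \eqref{eq:JL} comes from a theorem of Wei and Xu \cite{WX}, which builds on \cite{BR}. It expresses $N(X,T)$ as a sum over $\Br X/\Br k$ of products of local integrals. Lee \cite{Lee} rewrote this sum through $\kappa$-orbital integrals for elliptic regular conjugacy classes in any simply connected group. Both results assume an equidistribution property, and both need a stabilizer without rational characters. For large reductive stabilizers, Zhang \cite{Zha20} obtained asymptotics with an implicit constant.

Logarithms appear when $\chi$ is reducible. Shapira and Zheng \cite{SZ} treated distinct rational roots, and Zhang \cite{Zha19} treated squarefree $\chi$. Cai and Deng \cite{CD} evaluated the constant for squarefree $\chi$ over any number field. Luo, Song and Zeng \cite{LSZ} then reached every monic $\chi$; theirs is the work closest to ours. Xie \cite{Xie} considered irreducible polynomials in maximal orders of certain central simple algebras over $\Q$.

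Three difficulties arise beyond $\mathfrak{gl}_n$. A fibre can contain infinitely many rational orbits. It need not contain a regular rational point. Finally, its real orbits have different rates of growth and need not approach a regular nilpotent orbit at infinity.

\subsection{Main results}
We study pairs $(g,x)\in G(\A)\times X(k)$ modulo $G(k)$. Call such a pair semistable if every rational parabolic subalgebra containing $x$ has non-negative height at $g$.

\subsubsection{\textbf{The mass of semistable pairs}}
When $gx$ is bounded, reduction theory describes these pairs through orbital integrals on Levi subalgebras (Proposition \ref{prop:bounded}). The contraction of a Slodowy slice carries this description to pairs with $gx$ of size $T$ (Proposition \ref{prop:mass}). All rational orbits with a given semisimple part are handled together, and none is classified.

\subsubsection{\textbf{Equidistribution}}
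Most semistable pairs lie over a fixed compact subset of $G(\A)/G(k)$, whatever the value of $gx$ at infinity (Proposition \ref{prop:nondiv}). With Ratner's theorem, this uniformity forces equidistribution (Proposition \ref{prop:equi}).

Several ideas come from earlier work. Polytopes of heights occur in \cite{SZ,Zha19,CD}. For $\mathfrak{gl}_n$, their restriction to a chamber and the use of unipotent invariance at a nilpotent limit are in \cite{LSZ}. The stability condition is modelled on that for Higgs bundles \cite{Beh,CL}. The rescaling of slices goes back to Barbasch and Vogan \cite{BV}.

\subsubsection{\textbf{Conclusion}}
The \emph{asymptotic cone} of a set $E\subset\fg(k_\infty)$ consists of the limits of $z_j/T_j$ with $z_j\in E$ and $T_j\to\infty$. For $x\in\fg(k)$ with semisimple part $x_s$, put
\[
\left\{\begin{array}{l}
\delta(x)=\textit{half the real dimension of the asymptotic cone of $G(k_\infty)x$};\\
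r(x)=\textit{the $k$-rank of the centralizer $G_{x_s}$}.
\end{array}\right.
\]

\begin{theorem}\label{thm:A}
Let $k,\fg,X,\Lambda$ and $\|\cdot\|$ be arbitrary, with $X(k)\cap\Lambda\ne\emptyset$. Let $(\delta,r)$ be the lexicographic maximum of $(\delta(x),r(x))$ over $x\in X(k)\cap\Lambda$. Then
\[
N(X,T)\sim c\,T^{\delta}(\log T)^{r}\quad\text{with } c>0.
\]
\end{theorem}

The constant is given in terms of orbital integrals by \eqref{eq:mu} and \eqref{eq:ce}. Theorem \ref{thm:measure} also determines the limiting distribution of $x/T$. For example, let $E$ be any finite-dimensional division algebra over $\Q$. The number of nilpotent elements of norm at most $T$ in an order of $\mathrm M_n(E)$ is asymptotic to $c\,T^{[E:\Q]n(n-1)/2}(\log T)^{n-1}$.

The formula takes a closed form when the regular orbit $X^{\reg}\subset X$ has a rational point $x_0$. Let $y_0$ be its semisimple part. Its nilpotent part lies in the Lie algebra of a unique Borel subgroup $B_0$ of $G_{y_0}$. Choose a maximal $k$-torus $\rS\subset B_0$. We use the following notations.
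\begin{itemize}
\item $D=\frac12\dim X$, $r$ is the $k$-rank of $\rS$, and $W_0$ is the relative Weyl group of $G_{y_0}$.
\item $\Pi$ is the set of Galois-fixed points in the convex hull of $W\rho^\vee\subset X_*(\rS)\otimes\R$. Here $W$ is the absolute Weyl group and $\rho^\vee$ is half the sum of the positive coroots. Volume is normalized by the lattice dual to the group of $k$-characters of $\rS$.
\item $L(s)=\prod_{v<\infty}L_v(s)$ is the Artin $L$-function of $X^*(\rS)$, and $L^*(1)=\lim_{s\to1}(s-1)^rL(s)$.
\item The map $G_{x_0}\subset B_0\to\rS$ attaches to $x\in X^{\reg}(k_v)$ a class in $\mathrm H^1(k_v,\rS)$. Its Tate--Nakayama pairing with $\xi\in\Pic\rS=\mathrm H^1(k,X^*(\rS))$ is a root of unity $\xi_v(x)$.
\item $\omega_X$ is an invariant gauge form on $X^{\reg}$, and $\Lambda_v$ is the closure of $\Lambda$ in $\fg(k_v)$.
\end{itemize}

\begin{theorem}\label{thm:B}
Suppose that $[\fg,\fg]$ is absolutely simple, that it is quasi-split at the Archimedean places, and that $X^{\reg}(k)\neq\emptyset$. Then, up to an error $o(T^{dD}(\log T)^r)$, the number $N(X,T)$ equals
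\[
\frac{\vol\Pi}{\#W_0}\,\frac{L^*(1)}{|\Delta_k|^{D}}\,(d\log T)^r\sum_{\xi\in\Pic\rS}\ \int\limits_{\substack{x\in X^{\reg}(k_\infty)\\ \|x\|\le T}}\!\!\xi_\infty\,|\omega_X|_\infty\prod_{v<\infty}\frac1{L_v(1)}\int\limits_{X^{\reg}(k_v)\cap\Lambda_v}\!\!\xi_v\,|\omega_X|_v .
\]
This expression has exact order $T^{dD}(\log T)^r$ if and only if $\delta(x)=dD$ for some $x\in X(k)\cap\Lambda$.
\end{theorem}

If $G$ is quasi-split, the Kostant section provides $x_0$ in every fibre. In the split case we get a formula of the shape \eqref{eq:JL}. Let $\fg$ be the Lie algebra of a split reductive group over $\Z$ with irreducible root system. Let $d_1,\dots,d_\ell$ be the degrees of $W$, and let $\fu$ be the standard maximal nilpotent subalgebra, with Chevalley coordinates. Let $\bK_v^{\ad}$ be the standard maximal compact subgroup of $G^{\ad}(k_v)$. Take $x_0$ on the standard Kostant section, and call $\xi$ \emph{unramified} if $\xi_v$ is $\bK_v^{\ad}$-invariant for every $v$. Take for $\omega_X$ the top power of the Kirillov--Kostant form. We scale it, independently of $X$, so that on the nilpotent cone it becomes $\pm d\bar u\,dY$ in the coordinates $(\bar u,Y)\mapsto \bar uY$, where $Y\in\fu$ and $\bar u$ lies in the opposite unipotent group. The normalized local orbital integrals are
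\[
\cO_v^\xi=\frac{\prod_j\zeta_v(d_j)}{L_v(1)}\int_{X^{\reg}(k_v)\cap\fg(\cO_v)}\xi_v\,|\omega_X|_v .
\]

\begin{corollary}\label{cor:C}
Let $\Lambda=\fg(\cO_k)$, and let the norm be invariant under $\bK^{\ad}_v$ for $v\mid\infty$. Let $w_\fu$ be the volume of the unit ball in $\fu(k_\infty)$. For every fibre $X$,
\[
N(X,T)=C_T\Big(\sum_{\xi\ \mathrm{unramified}}\ \prod_{v<\infty}\cO_v^\xi+o(1)\Big),\qquad
C_T=\frac{\vol\Pi}{\#W_0}\,\frac{L^*(1)\,w_\fu\,T^{dD}(d\log T)^r}{|\Delta_k|^{D}\prod_j\hat\zeta_k(d_j)} .
\]
Almost all factors $\cO^\xi_v$ equal $1$. If $X$ contains an integral point of the standard Cartan subalgebra, then $r=\ell$ and $N(X,T)\sim C_T$.
\end{corollary}

For instance, for the nilpotent cone of $\mathfrak{sp}_4(\Z)$ and the Hilbert--Schmidt norm we have $\vol\Pi=7$, $\#W_0=8$, $w_\fu=\pi^2/4$ and $\hat\zeta(2)\hat\zeta(4)=\pi^3/540$. Hence
\[
N(X,T)\sim\frac{945}{8\pi}\,T^4(\log T)^2 .
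\]
Remark \ref{rem:gln} compares the case of $\mathfrak{gl}_n$ with earlier results. We obtain leading terms only, with no rate of convergence.

\medskip
\textbf{Organizations.}
Section \ref{sec:fibre} describes the parabolic subgroups attached to points of $X$ and fixes measures. Section \ref{sec:bounded} treats bounded elements, and Section \ref{sec:arch} rescales them. Section \ref{sec:equi} proves equidistribution. The results above are deduced in Section \ref{sec:main}.

\subsection{Notations}
\begin{itemize}
\item $\A=k_\infty\times\A_f$ is the ring of adeles and $\Delta_k$ is the discriminant. For finite $v$, $\cO_v$ is the ring of integers of $k_v$ and $q_v$ is the size of its residue field.
\item The measure on $k_v$ is Lebesgue measure for real $v$ and twice Lebesgue measure for complex $v$. For finite $v$ it gives $\cO_v$ volume $1$.
\item In these three cases $\zeta_v(s)$ is $\pi^{-s/2}\Gamma(s/2)$, $(2\pi)^{1-s}\Gamma(s)$ and $(1-q_v^{-s})^{-1}$. We put $\hat\zeta_k=\prod_v\zeta_v$.
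\item Adelic groups carry Tamagawa measures, and $\tau(\cdot)$ is the Tamagawa number. We use strong approximation and the Hasse principle for $G$ \cite{PR}, and $\tau(G)=1$ \cite{Kot88}.
\item We write $gx$ for $\Ad(g)x$, and $x=x_s+x_n$ for the Jordan decomposition, central elements being semisimple. A subscript $x$ denotes a centralizer.
\item Parabolic subgroups $P=MU$ are rational unless called real, and maximal ones are proper. Their Lie algebras are $\mathfrak p=\fm\oplus\fu$. The character $\det(\Ad|_\fu)$ is written $2\rho_P$, and $A_M$ is the maximal split central torus of $M$.
\item $\fa_P=\Hom(X^*(M)_k,\R)$ carries the measure for which $\Hom(X^*(M)_k,\Z)$ has covolume $1$. Its positive chamber is $\fa_P^+$. A zero-dimensional space has volume $1$.
\item Convergence of measures is tested on continuous functions of compact support.
\end{itemize}

\section{The fibre \texorpdfstring{$X$}{X}}\label{sec:fibre}
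Section \ref{sec:main} reduces the problem to the following situation, which we assume in Sections \ref{sec:fibre}--\ref{sec:equi}:
\begin{equation}\label{eq:standing}
k=\Q,\qquad \fg\text{ is simple over }\Q,\qquad G(\R)\text{ is not compact}.
\end{equation}
Fix an embedding $G\subset\mathrm{SL}_m$, a minimal parabolic subgroup $P_0=M_0U_0$, and a maximal compact subgroup $\bK\subset G(\A)$ in good position relative to $M_0$. Fix also a locally constant function $\phi\ge0$ of compact support on $\fg(\A_f)$.

\subsection{Classes and parabolic subgroups}\label{sec:classes}
A \emph{class} is the set of all elements of $\fg(\Q)$ whose semisimple parts lie in one $G(\Q)$-orbit. All points of $X$ have the same characteristic polynomial in $\mathfrak{sl}_m$. So on $X$ the element $x_s$ is a fixed rational polynomial in $x$. Thus for $x\in X(\Q)$ with $\phi(x)>0$, it lies in a fixed lattice and in the closed orbit of $X$. The lattice points of a closed orbit form finitely many orbits of an arithmetic group \cite[Theorem 6.9]{BHC}. Hence only finitely many classes in $X(\Q)$ meet the support of $\phi$.

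Fix a class $\fo\subset X(\Q)$, and let $r$ be the common value of $r(x)$ on it. For $y\in\fm(\Q)$ and $Y\in\fu(\Q)$, the element $(y+Y)_s$ is $U(\Q)$-conjugate to $y_s$. Therefore
\[
\fo\cap\mathfrak p=(\fo\cap\fm)+\fu(\Q).
\]
If $y\in\fo\cap\fm$, then $A_M\subset G_{y_s}$, so $\dim\fa_P\le r$. If equality holds, then $M_{y_s}/A_M$ is anisotropic. In that case $y$ is semisimple, and $P_y=M_yU_y$ is a minimal parabolic subgroup of $G_y$.

Let $\cI$ be the set of pairs $i=(P,y)$, where $P$ is standard with $\dim\fa_P=r$ and $y$ runs over representatives of the $M(\Q)$-orbits in $\fo\cap\fm$. It is finite: by conjugacy of maximal split tori in $G_y$, two such $y$ are conjugate under the rational normalizer of $A_M$. Moreover,
\begin{equation}\label{eq:cover}
\text{every $x\in\fo$ is $G(\Q)$-conjugate into $y+\fu$ for some $(P,y)\in\cI$.}
\end{equation}
Indeed, $x_n$ lies in the nilradical of a minimal parabolic subalgebra of $\fg_{x_s}$. A generic cocharacter defining this subalgebra defines a suitable $P$.

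For $i=(P,y)\in\cI$, call $x\in y+\fu$ \emph{principal} if $\dim G_x=\dim M_y$. Every $x\in y+\fu$ is $U$-conjugate to some $y+\nu$ with $\nu\in\fu_y$, rationally so if $x$ is rational. By Richardson's theorem \cite{Ric}, $P_y$ has a dense orbit in $\fu_y$, and $\dim G_{y+\nu}\ge\dim M_y$ with equality exactly on this orbit. So the principal elements form a dense open subset of $y+\fu$, contained in one geometric orbit $O_i$.

\begin{lemma}\label{lem:principal}
Let $x=y+\nu$ be principal, with $\nu\in\fu_y(\Q)$. Then $G_x\subset P_y$. A parabolic subgroup $Q$ satisfies $x\in\Lie Q$ if and only if it contains $M$ and $P_y$.
\end{lemma}
\begin{proof}
Every element of the dense $P_y$-orbit has a non-zero component in each simple relative root space of $G_y$. A rational nilpotent element of a minimal parabolic subalgebra lies in its nilradical. By the Bruhat decomposition, $P_y$ is therefore the only minimal parabolic subgroup of $G_y$ whose Lie algebra contains $\nu$. Hence any parabolic subgroup of $G_y$ whose Lie algebra contains $\nu$ contains $P_y$. The Jacobson--Morozov parabolic subgroup of $\nu$ in $G_y$ contains $G_x$, and its Levi factor has dimension at most $\dim G_x=\dim M_y$. So it equals $P_y$.

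If $x\in\Lie Q$, then $y,\nu\in\Lie Q$, so $Q_y\supset P_y$. Since $y$ lies in a rational Levi subalgebra of $\Lie Q$, the group $Q$ is defined by a rational cocharacter of $Q_y$. After conjugation by $Q_y(\Q)$, this cocharacter has values in $A_M$. Thus $Q\supset M$. The converse is clear.
\end{proof}

Let $\cQ_i$ be the finite set of maximal parabolic subgroups containing $M$ and $P_y$. For $Q\in\cQ_i$, the lemma gives an equivariant morphism $z\mapsto Q(z)$ from $O_i$ to the variety of conjugates of $Q$. It sends all principal elements of $y+\fu_y$ to $Q$.

\subsection{Heights}
Choose a lattice $\fg_\Z$ stable under the finite part of $\bK$, and a Euclidean norm on $\fg(\R)$. They define norms on $\bigwedge\fg(\Q_v)$ for all $v$. For a maximal parabolic subgroup $Q$, let $\bu_Q\in\bigwedge\fg_\Z$ be a primitive vector spanning the top exterior power of its nilradical. Put
\[
\eta_Q(g)=\sum_v\log\|g_v\bu_Q\|_v\qquad(g\in G(\A)).
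\]
By the product formula, $\eta_Q(g\gamma)=\eta_{\gamma Q\gamma^{-1}}(g)$ for $\gamma\in G(\Q)$. For $Q\in\cQ_i$ and $z\in O_i(\R)$, let $\bu_Q(z)$ be a unit vector on the corresponding line for $Q(z)$.

For $g=\kappa mu\in\bK M(\A)U(\A)$, define $H_P(g)\in\fa_P$ by $\langle\psi,H_P(g)\rangle=-\log|\psi(m)|$ for rational characters $\psi$ of $M$. For $\psi\in\fa_{P_0}^*$ put $|\psi|=\sum_\alpha|\langle\psi,\alpha^\vee\rangle|$, the sum being over the relative roots. Put $|Q|=|2\rho_{Q_1}|$, where $Q_1$ is the standard conjugate of $Q$.

\begin{lemma}\label{lem:heights}
\begin{enumerate}
\item Let $i=(P,y)\in\cI$ and $Q\in\cQ_i$. If $gy$ stays in a compact subset of $\fg(\A)$, then $\eta_Q(g)=-\langle2\rho_Q,H_P(g)\rangle+O(1)$.
\item There is $\varepsilon_0>0$ with the following property. For distinct conjugate maximal parabolic subgroups $Q,Q'$, there are maximal parabolic subgroups $Q_j$ and numbers $c_j\ge0$ such that
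\[
\sum_jc_j|Q_j|\le2|Q|-\varepsilon_0,\qquad \sum_jc_j\eta_{Q_j}\le\eta_Q+\eta_{Q'}+O(1)\ \text{ on }G(\A).
\]
The tuples $(c_j)$ lie in a fixed finite set, and the implied constant is independent of $Q,Q'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) As $y$ is semisimple, the map $G(\A)/G_y(\A)\to\fg(\A)$ is proper. As $G_y(\A)/P_y(\A)$ is compact, $g=cmu$ with $c$ in a fixed compact set, $m\in M_y(\A)$ and $u\in U_y(\A)$. Both sides are then $\log|(2\rho_Q)(m)|+O(1)$.

(2) Two parabolic subgroups contain a common minimal Levi subgroup. After a rational conjugation, we may assume that $Q,Q'\supset M_0$ and that $2\rho_Q+2\rho_{Q'}$ is dominant. Only finitely many pairs remain. Write $2\rho_Q+2\rho_{Q'}=\sum c_j2\rho_{Q_j}$ with $Q_j$ standard and $c_j\ge0$. The norm $|\cdot|$ is additive on closed chambers. Distinct Weyl conjugates are strictly separated by a root hyperplane. Hence $\sum c_j|Q_j|<2|Q|$.

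Now write $g=\kappa um\in\bK U_0(\A)M_0(\A)$. The component of $u\bu_Q$ of weight $2\rho_Q$ is $\bu_Q$. So $\eta_Q(g)\ge\log|(2\rho_Q)(m)|-O(1)$, and likewise for $Q'$. For the standard groups $Q_j$ there is equality up to $O(1)$.
\end{proof}

\subsection{Measures}
Choose an open subgroup $K'$ of the finite part of $\bK$ which fixes $\phi$, and for which $\Gamma=G(\Q)\cap K'$ is torsion-free. Let $G(\Q)$ act on pairs by $(g,x)\gamma=(g\gamma,\gamma^{-1}x)$. By strong approximation,
\[
\cW:=K'\backslash\{(g,x)\in G(\A)\times\fo\mid\phi(g_fx)>0\}/G(\Q)=\big(G(\R)\times\{x\in\fo\mid\phi(x)>0\}\big)/\Gamma .
\]
The projection $\pi:\cW\to G(\R)/\Gamma$ is a covering. Let $\sm$ be the pull-back of the invariant probability measure, multiplied by $\phi(g_fx)$. It is $G(\R)$-invariant. For $w=(g,x)$ put
\[
\bx(w)=g_\infty x\in X(\R),\qquad \eta(w)=\inf\{\eta_Q(g)\mid Q\text{ maximal},\ x\in\Lie Q\},
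\]
with $\inf\emptyset=+\infty$. The function $\eta$ is bounded below over compact subsets of $G(\R)/\Gamma$, and
\begin{equation}\label{eq:lip}
\eta(bw)=\eta(w)+O(\log(2+\|b\|))\qquad(b\in G(\R)).
\end{equation}

Define $\gamma_P>0$ by $dg=\gamma_P|(2\rho_P)(m)|\,d\kappa\,dm\,du$ for $g=\kappa mu$, where $\vol\bK=1$. For a function $\Phi$ on $\fg(\A)$ put
\[
\Phi_P(z)=\gamma_P\int_{\bK}\int_{\fu(\A)}\Phi(\kappa(z+Y))\,dY\,d\kappa\qquad(z\in\fm(\A)).
\]
For $i=(P,y)\in\cI$ and $f\in C_c(\fg(\R))$, consider the orbital integral
\begin{equation}\label{eq:mu}
\begin{aligned}
\mu_i(f)&=\tau(M_y)\int_{M(\A)/M_y(\A)}(f\otimes\phi)_P(my)\,dm\\
&=\int_{M(\A)^1/M(\Q)}\sum_{y'\in M(\Q)y}(f\otimes\phi)_P(my')\,dm .
\end{aligned}
\end{equation}
The two expressions agree because $M$ and $M_y$ have the same rational characters: the centralizer of $y$ in the derived group of $M$ is connected and anisotropic. Since $M_y(\A)^1/M_y(\Q)$ is compact, the last integrand has compact support. The measure $\mu_i$ is parabolically induced from an invariant measure on a closed orbit. So it is a $G(\R)$-invariant Radon measure on $\fg(\R)$, and it is carried by $O_i(\R)$.

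\section{Bounded elements and orbital integrals}\label{sec:bounded}

\begin{proposition}\label{prop:bounded}
Let $E\subset\fg(\R)$ be a bounded open set.
\begin{enumerate}
\item For $t\ge1$ we have $\sm\{\bx\in E,\ \eta\ge-t\}\ll t^r$.
\item There are a partition $\bx^{-1}(E)=\cW_*\sqcup\bigsqcup_{i\in\cI}\cW_i$ and maps $H:\cW_i\to\fa_P^+$, for $i=(P,y)$, with the following properties as $t\to\infty$.
\begin{itemize}
\item $\sm(\cW_*\cap\{\eta\ge-t\})=o(t^r)$.
\item The image of $t^{-r}\sm|_{\cW_i}$ under $(\bx,H/t)$ tends to $\mu_i\otimes dH$ on $E\times\overline{\fa_P^+}$.
\item For $w\in\cW_i$ we have $\bx(w)\in O_i(\R)$ and, uniformly in $w$ and $b\in G(\R)$,
\begin{equation}\label{eq:eta}
\eta(bw)=\min_{Q\in\cQ_i}\Big(\log\|b\,\bu_Q(\bx(w))\|-\langle2\rho_Q,H(w)\rangle\Big)+O(1).
\end{equation}
\end{itemize}
\item Each $\mu_i$ is carried by $\bx(\cW)$, and $\bx(\cW)\subset\bigc\cup_i\operatorname{supp}\mu_i$.
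\end{enumerate}
\end{proposition}
\begin{proof}
We use Arthur's partition \cite[Lemma 6.4]{Art}. For $R$ deep in $\fa_{P_0}^+$, it writes $G(\A)/G(\Q)$ as the disjoint union, over standard $P$, of injective images of sets
\[
\mathcal S_P=\{\kappa me^{-H}u\mid\kappa\in\bK,\ m\in\Omega_P,\ H\in R_P+\fa_P^+,\ u\in U(\A)\}/P(\Q).
\]
Here $R_P$ is the projection of $R$, and $e^{-H}\in A_M(\R)^0$. The sets $\Omega_P\subset M(\A)^1$ are bounded modulo $M(\Q)$, and they contain any given compact set when $R$ is deep enough. A point of $\mathcal S_P$ has a representative $ce^{-H_0}$, where $c$ lies in a compact set independent of $R$. For simple roots $\alpha$, the numbers $\alpha(H_0)$ are bounded below independently of $R$, and $\alpha(H_0)\ge\alpha(R)$ if $\alpha$ is not a root of $M$.

Suppose that $g$ is such a representative, $g_\infty x\in E$ and $\phi(g_fx)>0$. Then $x$ lies in a fixed lattice and $e^{-H_0}x$ is bounded. Since $e^{-H_0}$ expands the nilradical opposite to $\fu$, we get $x\in\mathfrak p$ when $R$ is deep enough. Fix such an $R$. We also require that, for $f$ supported in $E$, the last integrand in \eqref{eq:mu} vanish outside $\Omega_P$. Only groups $P$ with $\dim\fa_P\le r$ now contribute.

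For $f\in C_c(\fg(\R))$, consider the integral of $f\circ\bx$ over the pairs with $g\in\mathcal S_P$ and $x\in\mathfrak p$. It is the integral over $\kappa$, $m$, $H$ and $u\in U(\A)/U(\Q)$ of
\begin{equation}\label{eq:riemann}
\gamma_P\sum_{y'\in\fo\cap\fm}e^{-\langle2\rho_P,H\rangle}\sum_{Y\in\fu(\Q)}(f\otimes\phi)\big(\kappa m\,(e^{-H}ue^{H})\,(y'+e^{-H}Y)\big).
\end{equation}
We may take $m$ and $u$ in compact sets. Then $e^{-H}ue^H$ stays in a compact set, and finitely many $y'$ occur. Each inner sum is a Riemann sum of bounded mesh, for a function in a compact family. So \eqref{eq:riemann} is uniformly bounded. As the distance of $H$ from the walls tends to infinity, it tends uniformly to
\[
\gamma_P\sum_{y'}\int_{\fu(\A)}(f\otimes\phi)(\kappa(my'+Y))\,dY .
\]
The $Y$ on any fixed proper subvariety contribute $o(1)$, because $Y$ runs over the lattice points of a box all of whose sides tend to infinity.

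The maximal parabolic subgroups containing $P$ occur in the definition of $\eta$. Hence $\eta\ge-t$ forces $\|H\|\ll t$. This proves (1).

Let $\cW_i$ consist of the pairs in $\bx^{-1}(E)$ with $g\in\mathcal S_P$ and with $x$ conjugate under $M(\Q)$ to a principal element of $y+\fu$. Put $H(w)=H_P(g)$. The first two assertions of (2) follow from \eqref{eq:riemann} and \eqref{eq:mu} by dominated convergence. For the third, use $P(\Q)$ to arrange $x\in y+\fu_y$. Then $gy$ is a fixed polynomial in $gx$, so it stays in a compact set. Lemmas \ref{lem:principal} and \ref{lem:heights}(1) give \eqref{eq:eta}, since
\[
\eta_Q(bg)-\eta_Q(g)=\log\|b\,\bu_Q(\bx(w))\|.
\]

A real orbit charged by $\mu_i$ is open in $O_i(\R)$, so it meets $\bx(\cW)$ by (2). Conversely, by \eqref{eq:cover} we may represent any $w$ by $(g,x)$ with $x\in y+\fu$. Then $gx\in\bK(M(\A)y+\fu(\A))$ and $\phi(g_fx)>0$, so $\bx(w)\in\operatorname{supp}\mu_i$. This proves (3).
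\end{proof}

\section{Computation at the Archimedean place}\label{sec:arch}
In Sections \ref{sec:arch} and \ref{sec:equi} we assume that $\fo\ne\{0\}$ and $\cW\neq\emptyset$. Put
\[
\delta=\max\{\delta(x)\mid x\in\fo,\ \phi(x)>0\},\qquad A(T)=T^\delta(\log T)^r .
\]
In this section $\fg$ stands for $\fg(\R)$. Recall that $X(\R)$ and the nilpotent cone are finite unions of $G(\R)$-orbits.

\subsection{Slodowy slices}
For a nilpotent element $e$, choose an $\mathfrak{sl}_2$-triple $(e,h,\bar e)$, the zero triple if $e=0$. Put
\begin{gather*}
S_e=e+\fg_{\bar e},\qquad V=[\bar e,\fg],\qquad\delta_e=\tfrac12\dim G(\R)e,\\
a_T=\exp(\tfrac12(\log T)h),\qquad\theta_T=T^{-1}\Ad(a_T).
\end{gather*}
The maps $\theta_T$ preserve $S_e$ and contract it to $e$ as $T\to\infty$. Fix a continuous proper function $|\cdot|$ on $S_e$, positive away from $e$, with $|\theta_Tz|=|z|/T$.

We have $\fg=[V,z]\oplus\fg_{\bar e}$ for $z=e$, and hence, by contraction, for all $z\in S_e$. So
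\[
\fs_z=\{\zeta\in\fg\mid[\zeta,z]\in\fg_{\bar e}\}
\]
is a complement of $V$ which varies continuously with $z$. It satisfies $\fs_e=\fg_e$ and $a_T\fs_z=\fs_{\theta_Tz}$. We note two further consequences.
\begin{itemize}
\item $G(\R)S_e$ is an open cone. An orbit meets $S_e$ if and only if its asymptotic cone contains $e$.
\item If $e'\in S_e\setminus\{e\}$ is nilpotent, then $\delta_{e'}>\delta_e$.
\end{itemize}
In particular $\delta=\max\{\delta_e\mid\cW_e\ne\emptyset\}$, where $\cW_e=\bx^{-1}(S_e)$. Call $e$ \emph{leading} if $\cW_e\neq\emptyset$ and $\delta_e=\delta$.

Given a bounded open neighbourhood $S'$ of $e$ in $S_e$, choose a small ball $V_0\subset V$ about $0$. Then $(v,z)\mapsto\exp(v)z$ is a diffeomorphism from $V_0\times S'$ onto an open set $\cU$. The set $\cW_e$ is a submanifold of $\cW$, with tangent space $\fs_{\bx(w)}w$ at $w$. Fix a Lebesgue measure $dv$ on $V$. Let $\sigma_e$ be the measure on $\cW_e$ obtained by dividing the density of $\sm$ by $dv$.

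\begin{lemma}\label{lem:chart}
There is a continuous function $J\asymp1$ on $V_0\times S'$ such that, for Borel functions $F\ge0$ on $\cW$ and $T\geq1$,
\begin{equation}\label{eq:chart}
\int_{\bx\in T\cU}F\,d\sm=T^{\delta_e}\int_{V_0}\int_{\theta_T\bx(w)\in S'}F(\exp(v)a_Tw)\,J(v,\theta_T\bx(w))\,d\sigma_e(w)\,dv .
\end{equation}
\end{lemma}
\begin{proof}
The map $(v,w)\mapsto\exp(v)a_Tw$ is a bijection between the two domains. At $v=0$ its Jacobian is $\det(\Ad(a_T^{-1})|_V)$, which equals $T^{\delta_e}$ by $\mathfrak{sl}_2$-theory. For general $v$ it is multiplied by $J(v,\theta_T\bx(w))$. Here $J(v,z)$ is the determinant of the endomorphism of $V\oplus\fs_z$ which is $(1-e^{-\ad v})/\ad v$ on $V$ and the identity on $\fs_z$.
\end{proof}

The same construction applies to any invariant Radon measure $\mu$ on $X(\R)$, with the same $J$. It gives a measure $\sigma_{\mu,e}$ on $S_e$. Likewise, $J(v,e)\,dv$ is the restriction of an invariant measure $\beta_e$ on $G(\R)e$.

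\begin{lemma}\label{lem:tight}
If $e$ is leading, then $\bx(\cW_e)$ is bounded. For fixed $t\in\R$, let $\nu_{T,t}$ be the image of $A(T)^{-1}\sm|_{\eta\ge t}$ under $\bx/T$. As $T\to\infty$ these measures are bounded on compact sets, and every limit point is carried by the leading orbits.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the asymptotic cone of $\bx(\cW)$. Suppose that $z_j\in\bx(\cW_e)$ and $|z_j|\to\infty$. Then $\theta_{|z_j|}z_j$ accumulates at some $e'\in\mathcal N\cap S_e$ with $|e'|=1$. Since $\delta_{e'}>\delta_e$, the element $e$ is not leading.

Call a point of $\fg$ \emph{good} if it has a neighbourhood $E$ such that
\[
\sm\{\bx\in TE,\ \eta\ge-s\}\ll T^\delta s^r\qquad(T\ge1,\ s\ge1+\log T).
\]
Points outside $\mathcal N$ are good by Proposition \ref{prop:bounded}(1). We show that each $e\in\mathcal N$ is good, by descending induction on $\delta_e$. We first claim that
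\begin{equation}\label{eq:slicebound}
\sigma_e\{|\bx|\le R,\ \eta\ge-s\}\ll R^{\delta-\delta_e}s^r\qquad(R\ge1,\ s\ge1+\log R).
\end{equation}
For bounded $R$, this follows from Proposition \ref{prop:bounded}(1) and \eqref{eq:chart} with $T=1$. That settles the case of leading $e$. Otherwise, every point of the compact set $\{\frac12\le|z|\le1\}\subset S_e$ is good by induction. Apply \eqref{eq:chart} with $T=R$ and $V_0$ small, together with \eqref{eq:lip}. We get
\[
R^{\delta_e}\sigma_e\{R/2\le|\bx|\le R,\ \eta\ge-s\}\ll R^\delta s^r .
\]
A dyadic summation proves \eqref{eq:slicebound}.

For $0<\varepsilon\le1$ let $E_\varepsilon=\exp(V_0)\{|z|<\varepsilon\}$. By \eqref{eq:chart}, \eqref{eq:lip} and \eqref{eq:slicebound},
\[
\sm\{\bx\in TE_\varepsilon,\ \eta\ge-s\}\ll\varepsilon^{\delta-\delta_e}T^\delta s^r\qquad(T\ge1/\varepsilon,\ s\ge1+\log T).
\]
Taking $\varepsilon=1$ shows that $e$ is good. Letting $\varepsilon\to0$ shows that, if $\delta_e<\delta$, no limit point charges $\exp(V_0)e$. Since every limit point is carried by $\mathcal N$, the lemma follows.
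\end{proof}

This proof also applies to a non-zero invariant Radon measure $\mu$ on $X(\R)$, with $\eta=+\infty$ and $r=0$. Let $\delta_\mu=\max\{\delta_e\mid\sigma_{\mu,e}\ne0\}$. Together with \eqref{eq:chart}, it gives the limit formula
\begin{equation}\label{eq:BV}
T^{-\delta_\mu}\mu(f(\cdot/T))\longrightarrow\sum_{\delta_e=\delta_\mu}\sigma_{\mu,e}(S_e)\,\beta_e(f)\qquad(f\in C_c(\fg)),
\end{equation}
where the sum is over nilpotent orbits (compare \cite{BV}).

\subsection{The leading orbits}
Let $\fg_e^+=\fg_e\cap[e,\fg]$. For any triple through $e$, it is the span of the highest weight vectors of positive weight. It is the Lie algebra of a unipotent group.

\begin{lemma}\label{lem:generate}
Let $e$ be leading, and let $(e,h,\bar e)$ be any triple.
\begin{enumerate}
\item $\fg_e^+$ and $\bar e$ generate the sum $\fg^{\mathrm{nc}}$ of the non-compact simple ideals of $\fg$.
\item Let $\bu$ span the top exterior power of the nilradical of a proper real parabolic subalgebra. If $\fg_e^+\bu=0$, then all weights of $h$ occurring in $\bu$ are positive.
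\end{enumerate}
\end{lemma}
\begin{proof}
(1) Some non-zero $x\in\fo$ has $\phi(x)>0$: if $0\in\fo$ and $\phi(0)>0$, take a sufficiently divisible nilpotent element. Since $\fg(\Q)$ is simple, a non-zero rational element has a non-zero component in every simple ideal of $\fg$. Non-zero orbits in a non-compact simple Lie algebra are unbounded. By the slice criterion, the asymptotic cone of a product of orbits is the product of their asymptotic cones. Hence $\delta>0$, and a leading $e$ has a non-zero component in every non-compact simple ideal.

The subalgebra in question contains all eigenspaces of $\ad h$ with non-zero eigenvalue. These generate an ideal, and this ideal contains $e$. So it is $\fg^{\mathrm{nc}}$.

(2) Each weight component of $\bu$ is killed by $\fg_e^+$, and in particular by $e$. So the weights are non-negative. The component $\bu_0$ of weight zero is also killed by $\bar e$, hence by $\fg^{\mathrm{nc}}$. If $\bu_0=\lim a_T^{-1}\bu$ were non-zero, it would belong to a proper real parabolic subalgebra, since the flag variety is compact. That subalgebra would contain $\fg^{\mathrm{nc}}$, which is impossible.
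\end{proof}

Fix a leading $e$, a pair $i=(P,y)\in\cI$ and $Q\in\cQ_i$. For $z\in O_i(\R)\cap S_e$, let $\lambda_Q(z)$ be the largest weight of $h/2$ occurring in $\bu_Q(z)$. Call $z$ \emph{generic} if all the $\lambda_Q$ are constant near $z$ on the analytic manifold $O_i(\R)\cap S_e$. The generic points form an open subset of full measure. Uniformly on its compact subsets,
\begin{equation}\label{eq:lambda}
\log\|a_T\bu_Q(z)\|=\lambda_Q(z)\log T+O(1).
\end{equation}

\begin{lemma}\label{lem:positive}
If $z$ is generic, then the component $\bu^+$ of $\bu_Q(z)$ of largest weight is killed by $\fg_e^+$, and $\lambda_Q(z)>0$.
\end{lemma}
\begin{proof}
Let $\lambda=\lambda_Q(z)$, and let $F$ be the sum of the weight spaces of weight at most $\lambda$. Near $1$, the set $\{b\in G(\R)\mid bz\in S_e\}$ is a manifold with tangent space $\fs_z$, and $b\bu_Q(z)\in F$ on it. Thus $\fs_z\bu_Q(z)\subset F$. Apply $T^{-\lambda}a_T$ and let $T\to\infty$. Since $a_T\fs_z\to\fg_e$, we get $\fg_e\bu^+\subset F$. Comparing weights gives $\fg_e^+\bu^+=0$. Lemma \ref{lem:generate}(2) now applies to $\bu^+=\lim T^{-\lambda}a_T\bu_Q(z)$.
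\end{proof}

\subsection{The limiting mass}
For generic $z$ put
\[
\Pi_i(z)=\{H\in\fa_P^+\mid\langle2\rho_Q,H\rangle\le\lambda_Q(z)\text{ for all }Q\in\cQ_i\}.
\]
This polytope is bounded, since $\cQ_i$ contains the maximal parabolic subgroups above $P$. It has positive volume by Lemma \ref{lem:positive}, and only finitely many polytopes occur. Define
\begin{equation}\label{eq:ce}
c_e=\sum_{i\in\cI}\int_{S_e}\vol\Pi_i(z)\,d\sigma_{\mu_i,e}(z),\qquad \nu_\fo=\sum_{\text{leading orbits}}c_e\beta_e .
\end{equation}

\begin{proposition}\label{prop:mass}
We have $0<c_e<\infty$ for every leading $e$. For every fixed $t\in\R$, the measures $\nu_{T,t}$ tend to $\nu_\fo$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:bounded}(3), each $\sigma_{\mu_i,e}$ is carried by the bounded set $\bx(\cW_e)$, and some $\mu_i$ charges the open set $G(\R)S_e$. Hence $0<c_e<\infty$. We claim that
\begin{equation}\label{eq:claim}
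(\log T)^{-r}\sigma_e\{w\mid\eta(a_Tw)\ge t\}\longrightarrow c_e\qquad(t\in\R).
\end{equation}
Choose $S'$ containing the closure of $\bx(\cW_e)$. Choose $f_1\ge0$ in $C_c(\cU)$ with $\int J(v,z)f_1(\exp(v)z)\,dv=1$ for $z\in\bx(\cW_e)$. By \eqref{eq:chart} with $T=1$, the measure in \eqref{eq:claim} is the integral of $f_1\circ\bx$ over the set of $w$ such that
\[
\eta(a_T\exp(-v)w)\ge t,\qquad\text{where }\bx(w)=\exp(v)z .
\]
Apply Proposition \ref{prop:bounded}(2) with $E=\cU$. On this set $\eta(w)\ge-O(\log T)$, so $\cW_*$ is negligible and $H/\log T$ is bounded on each $\cW_i$. By \eqref{eq:eta} and \eqref{eq:lambda}, the condition on $\cW_i$ reads
\[
\langle2\rho_Q,H(w)/\log T\rangle\le\lambda_Q(z)+O(1/\log T)\qquad(Q\in\cQ_i),
\]
locally uniformly for generic $z$. The points $\exp(v)z$ with $z$ generic form an open subset of $\overline{O_i(\R)}\cap\cU$ of full $\mu_i$-measure. The boundary of $\Pi_i(z)$ has measure zero. So the convergence to $\mu_i\otimes dH$ proves \eqref{eq:claim}.

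Now let $f\ge0$ lie in $C_c(\cU)$. In \eqref{eq:chart} we have $\theta_T\bx(w)\to e$ uniformly, and $\eta(\exp(v)a_Tw)=\eta(a_Tw)+O(1)$. Since the limit in \eqref{eq:claim} is independent of $t$, we get $\nu_{T,t}(f)\to c_e\beta_e(f)$. By \eqref{eq:lip}, the same holds on every $G(\R)$-translate of $\cU$. Lemma \ref{lem:tight} completes the proof.
\end{proof}

\section{Equidistribution}\label{sec:equi}
\subsection{Non-divergence}
We use the following theorem of Eskin, Mozes and Shah, which extends work of Dani and Margulis.

\begin{theorem}[{\cite[\S3]{EMS97}]}\label{thm:EMS}
Fix $l$ and $n_0$. Consider maps $F:\R^l\to G(\R)$ whose matrix entries, on each line of unit speed, are linear combinations of at most $n_0$ functions $t^je^{\lambda t}$ with $j,|\lambda|\le n_0$. Let $B\subset\R^l$ be a sufficiently small ball. For $c,\varepsilon>0$ there is a compact set $C\subset G(\R)/\Gamma$ such that each such $F$ satisfies one of the following:
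\begin{itemize}
\item $\sup_B\eta_Q\circ F<-c$ for some maximal parabolic subgroup $Q$;
\item $F(\zeta)\Gamma\in C$ for a proportion at least $1-\varepsilon$ of the points $\zeta\in B$.
\end{itemize}
\end{theorem}

The first alternative involves all $Q$, whereas $\eta$ involves only those with $x\in\Lie Q$. We bridge this gap by an argument modelled on the uniqueness of the Harder--Narasimhan reduction \cite{Beh}.

\begin{proposition}\label{prop:nondiv}
For $\varepsilon>0$ there is a compact set $C_\varepsilon\subset G(\R)/\Gamma$ such that, for every Borel set $E\subset\fg(\R)$,
\[
\sm\{\bx\in E,\ \pi\in C_\varepsilon\}\ge(1-\varepsilon)\,\sm\{\bx\in E,\ \eta\ge0\}.
\]
\end{proposition}
\begin{proof}
We may assume that $G(\R)/\Gamma$ is not compact. Fix a semisimple $y\in\fo$. Let $Z_0$ be the identity component of the intersection of $G$ with the algebraic group of units of the matrix algebra $\Q[y]$. Put $Z=Z_0\times\mathbb G_a$. Each $x\in\fo$ defines a homomorphism
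\[
\iota_x:Z\to G_x,\qquad(q(y),t)\mapsto q(x_s)\exp(tx_n),
\]
where $q$ denotes a polynomial. The Lie algebra of its image contains $x$. The group $Z(\R)$ acts on $\cW$ by $(g,x)\mapsto(g\,\iota_x(z),x)$, and this action preserves $\sm$ and $\bx$.

Choose finitely many $z_j\in Z(\Q)$ which generate a Zariski dense subgroup. Each $\iota_x(z_j)$ is a fixed rational polynomial in $x$. So its denominators are bounded uniformly when $\phi(x)>0$.

Let $B$ be a small ball about $0$ in $\Lie Z(\R)$. Let $w=(g,x)$ satisfy $\eta(w)\ge0$, with $g\in G(\R)$ and $\phi(x)>0$. Put
\[
\Theta(Q)=\sup_{\zeta\in B}\eta_Q(g\,\iota_x(\exp\zeta)).
\]
We claim that $\Theta(Q)\ge-c$ for all maximal $Q$, with $c$ independent of $w$.

The functions $z\mapsto\|g\,\iota_x(z)\bu_Q\|^2$ lie in a finite-dimensional space of regular functions on $Z$, independent of $g$, $x$ and $Q$. On this space the supremum over $\exp B$ is a norm. Equivalence of norms and the bound on denominators give
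\begin{equation}\label{eq:translate}
\Theta(Q')\le\Theta(Q)+O(1)\qquad\text{for }Q'=\iota_x(z_j)\,Q\,\iota_x(z_j)^{-1}.
\end{equation}
For $F_j$ in this space and fixed $c_j\ge0$, we have $\sup\prod|F_j|^{c_j}\gg\prod\sup|F_j|^{c_j}$, by compactness of the unit sphere. So the second inequality of Lemma \ref{lem:heights}(2) also holds for $\Theta$.

Let $\vartheta=\inf_Q\Theta(Q)/|Q|$, and suppose that $\vartheta<0$. The infimum is attained at some $Q$, since the vectors $\bu_Q$ lie in a lattice. If every $\iota_x(z_j)$ normalized $Q$, then $x\in\Lie Q$ and $\Theta(Q)\ge\eta(w)\ge0$. So some $Q'$ as in \eqref{eq:translate} differs from $Q$. Lemma \ref{lem:heights}(2) gives
\[
\vartheta\,(2|Q|-\varepsilon_0)\le\sum_jc_j\Theta(Q_j)\le\Theta(Q)+\Theta(Q')+O(1)\le2\vartheta|Q|+O(1).
\]
Thus $\vartheta\ge-O(1)$, which proves the claim.

The eigenvalues of $d\iota_x(\zeta)$ are independent of $x$. Hence Theorem \ref{thm:EMS} applies uniformly to $F(\zeta)=g\,\iota_x(\exp\zeta)$. It gives $C_\varepsilon$ such that, whenever $\eta(w)\ge0$, we have $\pi(w\exp\zeta)\in C_\varepsilon$ for a proportion at least $1-\varepsilon$ of $\zeta\in B$. Integrate over $\bx^{-1}(E)\times B$ and use the invariance of $\sm$ and $\bx$.
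\end{proof}

\subsection{Counting in one class}
We also use Ratner's theorem \cite{Rat}, with the description of closed orbits in \cite[\S3]{Sha}. Let $U\subset G(\R)$ be a connected unipotent subgroup. Every ergodic $U$-invariant probability measure on $G(\R)/\Gamma$ is then the invariant measure on an orbit $g\mathbf H(\R)^0\Gamma/\Gamma$, where $\mathbf H$ is a connected $\Q$-subgroup with $g^{-1}Ug\subset\mathbf H(\R)$.

\begin{proposition}\label{prop:equi}
For $f\in C_c(\fg(\R))$,
\[
\frac1{A(T)}\sum_{x\in\fo}\phi(x)f(x/T)\longrightarrow\nu_\fo(f).
\]
\end{proposition}
\begin{proof}
Let $\tilde\nu_T$ be the image of $A(T)^{-1}\sm$ under $(\pi,\bx/T)$. It is a $G(\R)$-invariant measure on $G(\R)/\Gamma\times\fg(\R)$. Since $\eta$ is bounded below over compact sets, Proposition \ref{prop:mass} shows that these measures are locally bounded. It also shows that the second marginal of any limit point $\tilde\nu$ is at most $\nu_\fo$.

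Choose $\varphi_\varepsilon\in C_c(G(\R)/\Gamma)$ with values in $[0,1]$ and equal to $1$ on $C_\varepsilon$. Proposition \ref{prop:nondiv} gives $\tilde\nu(\varphi_\varepsilon\otimes f)\ge(1-\varepsilon)\nu_\fo(f)$ for all $f\ge0$. Hence the marginal equals $\nu_\fo$. Over each leading orbit, $\tilde\nu$ disintegrates into probability measures $\tilde\nu_e$ on $G(\R)/\Gamma$ with $\tilde\nu_{be}=b\tilde\nu_e$. Moreover,
\begin{equation}\label{eq:uniform}
\tilde\nu_e(\varphi_\varepsilon)\ge1-\varepsilon
\end{equation}
for almost all leading $e$, and so, by continuity, for all of them.

The measure $\tilde\nu_e$ is invariant under $U=\exp\fg_e^+$. Consider an ergodic component, with group $\mathbf H$, and a point $g\Gamma$ of its support with $g^{-1}Ug\subset\mathbf H(\R)$.

Suppose that $\mathbf H$ is reductive. By the Jacobson--Morozov theorem, $\Lie\mathbf H(\R)$ contains a triple through $g^{-1}e$. By Lemma \ref{lem:generate}(1), it contains $\fg^{\mathrm{nc}}$. The largest normal subgroup of $G$ inside $\mathbf H$ is defined over $\Q$, so $\mathbf H=G$. Since $G(\R)$ is connected, the component is the Haar measure.

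Suppose that $\mathbf H$ is not reductive. By \cite{BT}, it lies in a maximal parabolic $\Q$-subgroup $Q$. Then $U$ fixes $g\bu_Q$. Lemma \ref{lem:generate}(2) gives $a_T^{-1}g\bu_Q\to0$, so $a_T^{-1}g\Gamma$ leaves every compact set.

Let $p$ be the total mass of the components of the second kind. By Fatou's lemma,
\[
\limsup_{T\to\infty}\,(a_T^{-1}\tilde\nu_e)(\varphi_\varepsilon)\le1-p .
\]
But $a_T^{-1}\tilde\nu_e=\tilde\nu_{e/T}$ satisfies \eqref{eq:uniform}. Thus $p\le\varepsilon$ for every $\varepsilon$, and $p=0$. We conclude that $\tilde\nu_T\to dg\otimes\nu_\fo$. In other words, for $\varphi\in C_c(G(\R)/\Gamma)$,
\[
\frac1{A(T)}\int_{G(\R)/\Gamma}\varphi(g)\sum_{x\in\fo}\phi(x)f(gx/T)\,dg\longrightarrow\nu_\fo(f)\int\varphi\,dg .
\]
Choose $f_2\ge0$ in $C_c(\fg(\R))$ equal to $1$ near the support of $f$. For $g$ close to $1$ we have $|f(gz)-f(z)|\le\varepsilon f_2(gz)$ for all $z$. Take $\varphi\ge0$ of integral $1$, supported on the image of such $g$, and let $\varepsilon\to0$.
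\end{proof}

\section{Main Result}\label{sec:main}
We return to arbitrary $k$ and $\fg$.

\subsection{The general formula}
\begin{theorem}\label{thm:measure}
Let $\phi\ge0$ be a locally constant function of compact support on $\fg(\A_f)$ which does not vanish identically on $X(k)$. Let $(\delta,r)$ be the lexicographic maximum of $(\delta(x),r(x))$ over $x\in X(k)$ with $\phi(x)>0$. There is a non-zero invariant Radon measure $\nu$ on the nilpotent cone of $\fg(k_\infty)$ such that
\[
\frac1{T^\delta(\log T)^r}\sum_{x\in X(k)}\phi(x)f(x/T)\longrightarrow\nu(f)\qquad(f\in C_c(\fg(k_\infty))).
\]
\end{theorem}
\begin{proof}
Restriction of scalars changes neither the sum nor $\delta(x)$ and $r(x)$. So assume $k=\Q$. Decompose $\fg$ into its centre and its $\Q$-simple ideals. The central component is constant on $X$, and $\phi$ is a finite sum of non-negative product functions. By Section \ref{sec:classes}, the weighted counting measure is a finite sum of products of weighted counting measures on single classes in the simple ideals.

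If an ideal is compact over $\R$, or if the class is $\{0\}$, the corresponding measure has finite support. Both exponents are then $0$, and its rescalings tend to a point mass at $0$. Every other non-zero factor is covered by Proposition \ref{prop:equi}, with a non-zero limit by Proposition \ref{prop:mass}. The exponents add in products. The products with the largest pair of exponents give $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take for $\phi$ the characteristic function of $\prod_v\Lambda_v$. Replacing $T$ by $sT$ shows that $\nu(sE)=s^\delta\nu(E)$ for $s>0$. So $\nu$ gives measure zero to the unit sphere and positive measure $c$ to the unit ball. Approximate the characteristic function of the ball from above and below.
\end{proof}

\subsection{Fibres with a regular rational point}
\begin{proof}[Proof of Theorem \ref{thm:B}]
After a central translation we may assume $\fg=\Lie G$. This moves the ball by a bounded amount, which affects only the error term. We apply the previous sections to $\mathrm{Res}_{k/\Q}G$. Let $B_T$ be the ball of radius $T$. Let $M$ be the centralizer of the split part of $\rS$, so that $M_{y_0}=\rS$, and put $X_M=M\cdot y_0\cong M/\rS$. Let $\mathcal P$ be the set of parabolic subgroups $P=MU$ with $P_{y_0}=B_0$.

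\emph{Step 1: the classes which contribute.}
If $x$ is not regular, then $\delta(x)<dD$. So classes without regular elements are absorbed by the error term. In the other classes, principal means regular. We claim that the union of their index sets $\cI$ corresponds, by rational conjugation, to
\begin{equation}\label{eq:index}
\mathcal P\times\big(X_M(k)/M(k)\big).
\end{equation}
Let $(P',y')$ be such an index. Then $P'_{y'}$ is a Borel subgroup of $G_{y'}$ with maximal torus $M'_{y'}$. Some $g\in G(\bar k)$ carries $(y_0,B_0,\rS)$ to $(y',P'_{y'},M'_{y'})$, and $g$ is unique modulo $\rS$. Hence conjugation by $g$ is defined over $k$ on $\rS$. It follows that the class has rank $r$, and that $P=g^{-1}P'g$ is a well-defined element of $\mathcal P$. Rational parabolic pairs which are conjugate over $\bar k$ are conjugate over $k$. So $g\in\gamma M(\bar k)$ for some $\gamma\in G(k)$, which is unique modulo $M(k)$, and $\gamma^{-1}y'\in X_M(k)$. Conversely, each element of \eqref{eq:index} is conjugate to a unique index. This proves the claim.

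\emph{Step 2: the polytopes.}
Consider a class with $\delta=dD$. Its leading elements $e$ are regular at every place. By Lemma \ref{lem:positive}, $\bu^+$ belongs to a parabolic subalgebra containing $e$. Such a subalgebra contains the unique Borel subalgebra through $e$, for which $h/2=\rho^\vee$. Hence
\[
\lambda_Q(z)=d\max_{w\in W}\langle2\rho_Q,w\rho^\vee\rangle .
\]
This shows that $\Pi_i(z)\supset d\Pi\cap\fa_P^+$.

Conversely, choose a Borel subgroup inside $P$ over $\bar k$, and let $\rho_P^\vee\in\Pi$ be the projection of $\rho^\vee$ to $\fa_P$. A dominant weight restricts on $\fa_P$ to a non-negative combination of the $2\rho_Q$ with $Q\supset P$ maximal. So every $H\in\Pi_i(z)$ is dominant and is at most $d\rho_P^\vee$ in the dominance order. Thus $H\in d\Pi$, and $\Pi_i(z)=d\Pi\cap\fa_P^+$.

Proposition \ref{prop:equi}, \eqref{eq:ce} and \eqref{eq:BV} now give
\begin{equation}\label{eq:step2}
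N(X,T)=(d\log T)^r\sum_{P\in\mathcal P}\vol(\Pi\cap\fa_P^+)\sum_{y\in X_M(k)/M(k)}\mu_{(P,y)}(B_T)+o(T^{dD}(\log T)^r).
\end{equation}
Here classes with $\delta<dD$ are negligible on both sides, and classes which miss $\Lambda$ have $\mu_i=0$. Both facts follow from Proposition \ref{prop:bounded}(3) and \eqref{eq:BV}.

\emph{Step 3: the sum over $y$.}
This is the usual pre-stabilization \cite[\S9]{Kot86}. The map $\mathrm H^1(k,M)\to\mathrm H^1(k,G)$ has trivial kernel, so locally trivial classes in $\mathrm H^1(k,M)$ are trivial. Consider an $M(\A)$-orbit in $X_M(\A)$, with invariant $\mathrm{inv}\in\bigoplus_v\mathrm H^1(k_v,\rS)$. The rational orbits inside it then correspond to the preimages of $\mathrm{inv}$ in $\mathrm H^1(k,\rS)$. By Tate--Nakayama duality, there are $\#\ker^1(k,\rS)$ of them if $\mathrm{inv}$ is orthogonal to $\Pic\rS$, and none otherwise. By \cite{Ono}, $\tau(\rS)\,\#\ker^1(k,\rS)=\#\Pic\rS$. So the inner sum in \eqref{eq:step2} equals
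\begin{equation}\label{eq:step3}
\sum_{\xi\in\Pic\rS}\int_{X_M(\A)}\langle\mathrm{inv}(z),\xi\rangle\,\Phi_P(z)\,dz .
\end{equation}
Here $\Phi$ is the characteristic function of $B_T\times\prod\Lambda_v$, and $dz$ is the quotient of the Tamagawa measures.

\emph{Step 4: the local integrals.}
By Lemma \ref{lem:principal}, $X^{\reg}=G\times^P(X_M+\fu)^{\reg}$. The map $G_{x_0}\to\rS$ is induced by $P\to M$. So $\xi_v(g(z+Y))=\langle\mathrm{inv}_v(z),\xi\rangle$ for $g\in G(k_v)$.

Let $\bar U$ be the unipotent radical opposite to $U$. By the product formula, we may rescale our gauge forms over $k$. We take $\omega_G=(2\rho_P)(m)\,d\bar u\,\omega_M\,du$ on $\bar UMU$, and $\omega_X=d\bar u\,\omega_{X_M}\,dY$ on $\bar U\times(X_M+\fu)^{\reg}$. Define $\gamma_v$ by $|\omega_G|_v=\gamma_v|(2\rho_P)(m)|_v\,d\kappa\,|\omega_M|_v\,du$. The same constant converts integration over $\bar U(k_v)$ into integration over $\bK_v$. Thus
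\begin{equation}\label{eq:descent}
\int_{X^{\reg}(k_v)}F\,|\omega_X|_v=\gamma_v\int_{X_M(k_v)}\int_{\bK_v}\int_{\fu(k_v)}F(\kappa(z+Y))\,dY\,d\kappa\,|\omega_{X_M}|_v .
\end{equation}
Let $L_M$ be the Artin $L$-function of $X^*(M)$, and set the Archimedean factors of $L$ and $L_M$ equal to $1$. The definition of Tamagawa measures gives
\[
\gamma_P=\frac{L_M^*(1)}{|\Delta_k|^{\frac12\dim U}}\prod_v\frac{\gamma_v}{L_{M,v}(1)},\qquad
dz=\frac{L^*(1)}{L_M^*(1)\,|\Delta_k|^{\frac12\dim X_M}}\prod_v\frac{L_{M,v}(1)}{L_v(1)}|\omega_{X_M}|_v .
\]
The measure on $\fu(\A)$ contributes a further factor $|\Delta_k|^{-\frac12\dim U}$. Hence \eqref{eq:step3} equals
\[
\frac{L^*(1)}{|\Delta_k|^{D}}\sum_\xi\int_{X^{\reg}(k_\infty)\cap B_T}\xi_\infty|\omega_X|_\infty\prod_{v<\infty}\frac1{L_v(1)}\int_{X^{\reg}(k_v)\cap\Lambda_v}\xi_v|\omega_X|_v ,
\]
with an absolutely convergent product. This is independent of $P$.

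The chambers $\fa_P^+$, for $P\in\mathcal P$, tile the chamber of $B_0$. That chamber is a fundamental domain for $W_0$, and $W_0$ preserves $\Pi$. So $\sum_P\vol(\Pi\cap\fa_P^+)=\vol\Pi/\#W_0$. This proves the formula. The last assertion follows from Theorem \ref{thm:A} and Step 1.
\end{proof}

\subsection{Split Lie algebras}
\begin{proof}[Proof of Corollary \ref{cor:C}]
For $g\in G^{\ad}(k_v)$ we have $\xi_v(gx)=\psi_v(g)\xi_v(x)$. Here $\psi_v$ is the character of finite order obtained by pairing $\xi$ with the image of $g$ under
\[
G^{\ad}(k_v)\to\mathrm H^1(k_v,Z(G))\to\mathrm H^1(k_v,\rS).
\]
The measures and domains in Theorem \ref{thm:B} are $\bK_v^{\ad}$-invariant. So the term of $\xi$ vanishes unless $\xi$ is unramified. If it is unramified, then $\psi_v=1$ for $v\mid\infty$.

The $G^{\ad}(k_\infty)$-conjugates of the Kostant section form an open cone which contains all regular nilpotent elements. For unramified $\xi$, we have $\xi_\infty=1$ on its intersection with $X(k_\infty)$. The image of $T^{-dD}|\omega_X|_\infty$ under $x\mapsto x/T$ is $|\omega_{X/T}|_\infty$. The adjoint quotient is smooth on the regular locus, so there these measures tend to the corresponding measure on the nilpotent cone. By \eqref{eq:BV}, no mass accumulates on the other nilpotent orbits.

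For the Borel subgroup, the Gindikin--Karpelevich formula gives $\gamma_v=\zeta_v(1)^\ell/\prod_j\zeta_v(d_j)$ (see \cite{Lan}). Also $\zeta_v(1)=1$ for $v\mid\infty$. Apply \eqref{eq:descent} to the nilpotent cone. The Archimedean integral in Theorem \ref{thm:B} is then asymptotic to
\[
w_\fu\,T^{dD}\prod_{v\mid\infty}\prod_j\zeta_v(d_j)^{-1}.
\]
This gives the formula.

For almost all $v$, the invariant $\mathrm{inv}_v$ is trivial on $X_M(\cO_v)$. By \eqref{eq:descent} and Lang's theorem, the local integral is then
\[
q_v^{-2D}\,\frac{\#G(\mathbb F_{q_v})}{\#\rS(\mathbb F_{q_v})}=\frac{L_v(1)}{\prod_j\zeta_v(d_j)},
\]
so $\cO_v^\xi=1$.

Finally, let $y\in X(k)$ be an integral point of the standard Cartan subalgebra. Then $\rS$ is split and $\Pic\rS=0$. In the coordinates $\bar u(y+Y)$, the $Y$-directions are isotropic for the Kirillov--Kostant form, and their pairing with the $\bar u$-directions is independent of $y$. So $\omega_X=\pm d\bar u\,dY$, and \eqref{eq:descent} gives $\cO_v^0=1$ for every finite $v$.
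\end{proof}

\begin{remark}\label{rem:gln}
Let $\fg=\mathfrak{gl}_n$ and $\chi=\prod_ap_a^{m_a}$, with $p_a$ distinct and irreducible of degree $n_a$. Put $K_a=k[t]/(p_a)$. Then
\[
r=\sum_am_a-1,\qquad\#W_0=\prod_am_a!,\qquad\vol\Pi=n^{r-1}\prod_an_a^{m_a},\qquad L=\zeta_k^{-1}\prod_a\zeta_{K_a}^{m_a}.
\]
The volume is that of a zonotope, computed by the weighted Cayley formula. The group $\Pic\rS$ consists of the Galois characters of $k$ which become trivial over every $K_a$. In this case Corollary \ref{cor:C} is a form of the known results of \cite{CD,LSZ}.

For irreducible $\chi$, Theorem \ref{thm:B} is the formula of Wei and Xu. Under \eqref{eq:JLcond}, our $C_T$ is the constant of \cite{JL}, and the term $\xi=0$ is the product in \eqref{eq:JL}. There are $\epsilon(n-1)$ other unramified $\xi$, and each contributes $1$ by the fundamental lemma as applied in \cite[\S5]{JL}.

For $\mathfrak{gl}_n$, Theorem \ref{thm:measure} also allows congruence conditions and arbitrary test functions, whereas \cite[Theorem 1.1]{LSZ} imposes a symmetry at the real places in some cases. For a regular semisimple fibre in any split $\fg$, the factor $\cO_v^\xi$ is a normalized $\kappa$-orbital integral. These are the integrals to which the fundamental lemma \cite{Ngo} applies in large residue characteristic. Our proofs do not use it.
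\end{remark}

\end{document}
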